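\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,bm}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{model}{The model}

\newcommand{\md}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
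\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[Propagation of chaos without Fisher information]
{Uniform-in-time propagation of chaos for the Landau equation without Fisher information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the spatially homogeneous Landau equation, for every $\gamma\in[-3,1]$, from a general class of Kac walks with grazing collisions.
The class contains the microcanonical binary-collision process and Rutherford scattering with a vanishing angular cutoff.
Chaos propagates uniformly for $t\in[0,\infty)$, in Wasserstein distance, in $L^1$ and in entropy, and the initial data may have infinite Fisher information.
For $\gamma\in[-2,0]$, finite energy and entropy suffice.
For hard potentials we add a moment of any order above two.
In the Coulomb case we add an $L^p$ bound, with any $p>3/2$, and one polynomial moment.
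A time-reversal argument shows that almost every empirical limit is an H-solution.
A chain rule for truncated entropies then shows that there is only one H-solution for such data, and that it satisfies the entropy identity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a spatially homogeneous plasma, the accumulation of small deflections is modelled by the Landau equation
\begin{equation}\label{eq:Landau}
\partial_tf_t(v)=\frac12\nabla_v\cdot\int_{\R^3}a(v-w)\big(f_t(w)\nabla f_t(v)-f_t(v)\nabla f_t(w)\big)\md w,
\end{equation}
with
\[
a(z)=|z|^{\gamma}\big(|z|^2\mathrm{Id}-z\otimes z\big),\qquad\gamma\in[-3,1].
\]
Coulomb forces correspond to $\gamma=-3$.
Villani \cite{Vil98H} constructed global weak solutions, called H-solutions, for all data of finite energy and entropy.
Guillen--Silvestre \cite{GS} showed that the Fisher information $I(f)=\int|\nabla f|^2/f$ decreases along smooth solutions, which therefore exist for all time.

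Kac's program \cite{Kac} asks for a derivation of kinetic equations from conservative random collisions among $N$ particles.
In the form given to it in \cite{CCLLV,MM}, it also asks for convergence of the entropy and for uniformity in time.
For the Coulomb case, the derivations now available \cite{FW25,Tab,Du,FW26} all start from data of finite Fisher information.
The one based on binary jumps, due to Du \cite{Du}, uses a collision law chosen so that this quantity is monotone.
We show that neither restriction is needed.
At the particle level, the entropy and the conservation laws are enough to handle the singularity.

\begin{model}
For $N\ge2$, let $\beta_N(r,\md\theta)$, $r>0$, be a measurable family of measures on $[0,\pi]$ whose total mass is bounded in $r$.
Write a pair of distinct velocities as $(v,w)=(x+re/2,\,x-re/2)$, where $r=|v-w|$ and $e\in\Sp^2$.
In the process $\bm v^N(t)=(v_1^N(t),\dots,v_N^N(t))$, each unordered pair is deflected by an angle $\theta$ at rate $\frac2{N-1}\beta_N(r,\md\theta)$.
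The deflection keeps $x$ and $r$, and replaces $e$ by a uniform point $e'$ of the circle $\{e'\cdot e=\cos\theta\}$.
Pairs with $r=0$ do not move.
Put $\lambda_N(r)=\int\sin^2\theta\,\beta_N(r,\md\theta)$.
We assume the following, with constants independent of $N$.
\begin{itemize}
\item[(K1)] As $N\to\infty$, $\lambda_N(r)\to4r^\gamma$ and $\int\sin^3\theta\,\beta_N(r,\md\theta)\to0$, locally uniformly on $(0,\infty)$.
\item[(K2)] $\lambda_N(r)\le Cr^\gamma$. If $\gamma>0$, then also $C^{-1}\le\lambda_N(r)/\min\{r^\gamma,\Lambda_N\}\le C$ for $r\ge1$, where $1\le\Lambda_N\to\infty$.
\end{itemize}
\end{model}

In the microcanonical binary-collision (MBC) process of \cite{Du}, $h_N\beta_N(r,\cdot)$ is the law of the angular displacement of spherical Brownian motion at time $h_Nr^\gamma$.
Then $\lambda_N(r)=\frac2{3h_N}(1-\ee^{-6h_Nr^\gamma})$, and (K1)--(K2) hold for any sequence $h_N\to0$.
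For $\gamma=-3$ they also hold for Rutherford's cross-section with any cutoff $\epsilon_N\to0$:
\[
\beta_N(r,\md\theta)=\frac{\max\{r,\epsilon_N\}^{-3}}{4\log(1/\epsilon_N)}\,\frac{\sin\theta}{\sin^4(\theta/2)}\,\one_{\theta\ge\epsilon_N}\md\theta .
\]

Let $F_t^N$ be the law of $\bm v^N(t)$, let $F_t^{k|N}$ be its $k$-particle marginal, and put $\mu_t^N=\frac1N\sum_i\delta_{v_i^N(t)}$.
After a translation and a rescaling of velocity and time, we may work in the set $\cP_*$ of probability densities with mean $0$ and $\int|v|^2g=3$.
With $\cM$ the standard Gaussian and $\br v=(1+|v|^2)^{1/2}$, set
\[
\cH(g)=\int g\log\frac g\cM,\qquad
\cH_N(F)=\frac1N\int F\log\frac F{\cM^{\otimes N}},\qquad
M_m(g)=\int\br v^mg .
\]
Throughout, $G=g\otimes g$. For vector fields $X,Y$ on $\R^3$, let
\[
\cD_g(X,Y)=\iint G\,\big(X(v)-X(w)\big)\cdot a(v-w)\big(Y(v)-Y(w)\big)\md v\md w,\qquad\cD_g(X)=\cD_g(X,X).
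\]
The entropy dissipation is $D(g)=\frac14\cD_g(\nabla\log g)$ if $\sqrt g\in H^1_{\rm loc}$, and $+\infty$ otherwise.
An \emph{H-solution} is a weakly continuous path $g:[0,\infty)\to\cP_*$ such that, for all $t\ge0$ and $\varphi\in C_c^\infty(\R^3)$,
\begin{gather}
\cH(g_t)+\int_0^tD(g_s)\md s\le\cH(g_0)<\infty,\label{eq:EI}\\
\br{g_t-g_0,\varphi}=-\frac14\int_0^t\cD_{g_s}(\nabla\log g_s,\nabla\varphi)\md s.\label{eq:weak}
\end{gather}
When $\gamma>0$ we also require $M_{2+\gamma}(g_t)\in L^1_{\rm loc}([0,\infty))$.
Finally, for $\gamma\le-2$, put
\[
p_\gamma=\frac3{5+\gamma}\in\Big[1,\frac32\Big],\qquad\kappa=-\frac{3\gamma+4}2\in\Big[1,\frac52\Big].
\]
The space $L^{p_\gamma}$ is critical for the symmetry $f\mapsto\lambda^{5+\gamma}f(\lambda^2t,\lambda v)$ of \eqref{eq:Landau}.

\begin{theorem}\label{thm:main}
Let $\gamma\in[-3,1]$ and assume \textup{(K1)--(K2)}.
Let $f_0\in\cP_*$ have finite entropy, and let $F_0^N$ be exchangeable laws with
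\begin{equation}\label{eq:data}
F_0^{k|N}\rightharpoonup f_0^{\otimes k}\ \ (k\ge1),\qquad\E|v_1^N(0)|^2\to3,\qquad\cH_N(F_0^N)\to\cH(f_0),
\end{equation}
for instance $F_0^N=f_0^{\otimes N}$.
For $\gamma\in[-2,0]$ assume nothing more.
For $\gamma\in(0,1]$ assume $\sup_N\E|v_1^N(0)|^m<\infty$ for some $m>2$.
For $\gamma\in[-3,-2)$ assume $f_0\in L^p$ and $M_m(f_0)<\infty$, where
\begin{equation}\label{eq:pm}
p_\gamma<p\le3,\qquad m>\max\Big\{|\gamma|p_\gamma,\ \kappa\,\frac{p-1}{p-p_\gamma}\Big\}.
\end{equation}

Then exactly one H-solution $f$ starts from $f_0$.
It satisfies \eqref{eq:EI} with equality, and $\cH(f_t)\to0$ as $t\to\infty$.
Moreover, as $N\to\infty$:

1. For every $T>0$,
\[
\E\sup_{t\le T}W_2^2(\mu_t^N,f_t)\to0\qquad\text{and}\qquad\sup_{t\ge0}\E\,W_2^2(\mu_t^N,f_t)\to0.
\]

2. For every $k\ge1$,
\[
\sup_{t\ge0}\big\|F_t^{k|N}-f_t^{\otimes k}\big\|_{L^1(\R^{3k})}\to0.
\]

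3. The entropy per particle converges:
\[
\sup_{t\ge0}\big|\cH_N(F_t^N)-\cH(f_t)\big|\to0.
\]
\end{theorem}

\begin{remark}[The Coulomb case]
For $\gamma=-3$, condition \eqref{eq:pm} reads $3/2<p\le3$ and $m>\max\{9/2,\,5(p-1)/(2p-3)\}$.
The datum may be unbounded and discontinuous, may vanish on open sets, and may have polynomial tails.
If $I(f_0)<\infty$, then $f_0\in L^3$, and a moment of order $m>9/2$ suffices for every $\gamma\in[-3,-2)$.
The results of \cite{Tab,Du} require $m>3(2-\gamma)$, that is, $m>15$ for Coulomb forces.
\end{remark}

\subsection{Relation to existing works}

We group the literature by the object studied.

\smallskip
\textbf{Binary-collision models.}
The closest result is \cite[Theorem~1.1]{Du}.
It concerns the MBC process started from $f_0^{\otimes N}$ with $I(f_0)<\infty$, and assumes a moment of order $m>3(2-\gamma)$ if $\gamma<-2$, or of order $4$ if $\gamma\ge0$.
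It gives $W_2$ convergence on bounded time intervals and $L^1$ convergence of marginals at fixed times.
Theorem~\ref{thm:main} contains both convergence statements.
It removes the Fisher hypothesis, lowers the moments, allows other collision laws and correlated data, and adds entropic chaos and uniformity in time.

For the Boltzmann equation, Mischler--Mouhot \cite{MM} deduced entropic chaos from lower semicontinuity of the dissipation and the entropy identity of the limit; we use the same principle.
Erbar \cite{Erbar} and Basile--Benedetto--Orrieri \cite{BBO} derive the Boltzmann equation from Kac's walk through entropy-dissipation inequalities.

\smallskip
\textbf{Diffusive models.}
Quantitative results for $\gamma>-2$ are found in \cite{Car,FHau,FGui,FLW}, and those for $\gamma=0$ are uniform in time.
The Coulomb case was settled qualitatively by Feng--Wang \cite{FW25} and Tabary \cite{Tab}, using the dissipation of Fisher information.
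Very recently, Feng--Wang \cite{FW26} proved quantitative and uniform-in-time bounds on the entropy of $F_t^N$ relative to $f_t^{\otimes N}$, for the Landau--Coulomb master equation with product data.
They assume a Gaussian upper bound on $f_0$ and $|\nabla^k\log f_0|\lesssim\br v^k$ for $k=1,2$, so that $f_0$ also has a Gaussian lower bound.
For that model and those data, their conclusion is stronger than ours, which has no rate.
Corollary~\ref{cor:master} extends uniform-in-time chaos for the master equation to the data of Theorem~\ref{thm:main}.

\smallskip
\textbf{Uniqueness for the Landau equation.}
For very soft potentials, the usual theory compares solutions that both have extra integrability or regularity; see \cite{FG,Fou,CG,GL,HJL}.
Our empirical limits are only known to be H-solutions, so these results do not apply directly.
Tabary \cite{TabWS} compares an H-solution with a solution whose logarithmic derivatives are controlled.
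The uniqueness in Theorem~\ref{thm:main} holds among all H-solutions and assumes only integrability of the datum.
For data with just finite energy and entropy, Fournier--Gu\'erin \cite{FG} obtained well-posedness when $\gamma\in(1-\sqrt5,0)$; here this range becomes $[-2,0)$.

Several of our tools have known antecedents.
Lemma~\ref{lem:coercive} is a version, for arbitrary vector fields, of the coercivity estimates of Desvillettes \cite{Des} and Ji \cite{JiE}.
The truncated entropy inequality and its use in De Giorgi's method are due to Golse--Gualdani--Imbert--Vasseur \cite{GGIV}, for solutions built by approximation.
The chain rule of Appendix~\ref{app:chain} follows the mollification scheme of Carrillo--Delgadino--Desvillettes--Wu \cite{CDDW}, who treat the full entropy under additional integrability assumptions.
Lemma~\ref{lem:Fisher} is a variant, with fewer moments, of Ji's Fisher-production estimate \cite{JiF}; see also \cite{DGGL}.

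\subsection{Proof strategy}

As in \cite{Tab,Du}, we prove tightness, identify the limits, and show that they coincide.

The particle system has a density of size $\ee^{O(N)}$ with respect to its stationary version, which is reversible.
Exponential martingale bounds can therefore be used both forward and backward in time.
Adding the two directions cancels the singular drift of close collisions, as in the Lyons--Zheng decomposition \cite{LZ}.
This replaces the near-diagonal estimate that \cite{Tab,Du} obtain from Fisher information.
The backward martingale also gives \eqref{eq:EI} for almost every limiting path, with no need for an affinity theorem.

The main work is to show that an arbitrary H-solution is regular when $\gamma<-2$.
We split the entropy at a height $L$.
The part below $L$ obeys an exact chain rule.
Subtracting it from \eqref{eq:EI} leaves an inequality for the part above $L$.
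A sum over dyadic heights propagates the $L^p$ norm for a short time and forces equality in \eqref{eq:EI}.
De Giorgi's method then places the solution in a known stability class, and the entropy identity allows the argument to be restarted.
Fisher information appears only to bound smooth approximate solutions of \eqref{eq:Landau} at positive times.

The entropy identity yields entropic chaos at each time.
As in \cite{FW26}, large times are then controlled by the monotonicity of $\cH_N(F_t^N)$.
For this we prove that $\cH(f_t)\to0$ using no moment beyond the energy.

\smallskip
\emph{Layout of the paper.}
Section~\ref{sec:estimates} contains the basic estimates.
Sections~\ref{sec:tight} and~\ref{sec:identify} treat tightness and identification.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, using a regularity result from Section~\ref{sec:soft} and the chain rule from Appendix~\ref{app:chain}.
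Section~\ref{sec:discussion} discusses the master equation and what remains open.

We fix a smooth cutoff $\one_{B_3}\le\chi\le\one_{B_4}$ and put $\chi_R=\chi(\cdot/R)$.
We also fix a smooth convex function $\Psi$ with $\Psi=0$ on $[0,1]$ and $\Psi(s)=s-2$ for $s\ge3$, and put $\Psi_R(v)=R^2\Psi(|v|^2/R^2)$. Thus
\begin{equation}\label{eq:PsiR}
\tfrac12|v|^2\one_{|v|\ge2R}\le\Psi_R(v)\le|v|^2\one_{|v|\ge R}.
\end{equation}

\section{Entropy estimates for the collision process}\label{sec:estimates}

In Sections~\ref{sec:estimates}--\ref{sec:identify} we assume the hypotheses of Theorem~\ref{thm:main}, except that the additional hypothesis for $\gamma<-2$ is not used.

\subsection{Pair operators and time reversal}

A function $U(v,w)$ is symmetric exactly when it is even in $e$.
For such $U$, with $x$ and $r$ fixed, put $[U]=U(e')-U(e)$.
Write $\int\cdot\md\beta_N$ for integration over $\theta$ and the uniform azimuth, and define
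\[
K_NU=\int[U]\md\beta_N,\qquad\cA U=r^\gamma\Delta_{\Sp^2}U,\qquad\Gamma(U)=r^\gamma|\nabla_{\Sp^2}U|^2 .
\]
By evenness we may take $\theta\le\pi/2$. Taylor's formula on the sphere then gives
\begin{equation}\label{eq:Taylor}
\begin{gathered}
|[U]|\le C\sin\theta\,\|\nabla_{\Sp^2}U\|_\infty,\qquad|K_NU|\le C\lambda_N\|\nabla^2_{\Sp^2}U\|_\infty,\\
\big|K_NU-\tfrac14\lambda_N\Delta_{\Sp^2}U\big|\le C\|U\|_{C^3(\Sp^2)}\int\sin^3\theta\md\beta_N .
\end{gathered}
\end{equation}
For $\varphi^\oplus(v,w)=\varphi(v)+\varphi(w)$ we have $e\times\nabla_{\Sp^2}\varphi^\oplus=\frac12(v-w)\times(\nabla\varphi(v)-\nabla\varphi(w))$ and
\begin{equation}\label{eq:Aphi}
\cA\varphi^\oplus=\tfrac14a(v-w):\big(\nabla^2\varphi(v)+\nabla^2\varphi(w)\big)-r^\gamma(v-w)\cdot\big(\nabla\varphi(v)-\nabla\varphi(w)\big).
\end{equation}
If $\nabla\varphi$ and $\nabla^2\varphi$ are bounded, then
\begin{equation}\label{eq:phiplus}
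|\nabla_{\Sp^2}\varphi^\oplus|\le C_\varphi\min\{r,r^2\},\qquad|\nabla^2_{\Sp^2}\varphi^\oplus|\le C_\varphi r^2 .
\end{equation}
By dominated convergence, \eqref{eq:weak} extends to all such $\varphi\in C^2$.
If $D(g)+\iint Gr^{\gamma+2}<\infty$, integration by parts on each sphere gives
\begin{equation}\label{eq:forms}
-\tfrac14\cD_g(\nabla\log g,\nabla\varphi)=\br{G,\cA\varphi^\oplus}.
\end{equation}

Let $\PP$ be the law of the process, and let $\widehat\PP$ be its law when started from $\cM^{\otimes N}$.
The angular kernel is symmetric in $(e,e')$ and $\cM\otimes\cM$ does not depend on $e$.
Hence $\widehat\PP$ is invariant under time reversal on any interval $[0,t]$. Moreover,
\[
\frac{\md\PP}{\md\widehat\PP}=\ee^{NZ_N},\qquad Z_N=\frac1N\log\frac{F_0^N}{\cM^{\otimes N}}(\bm v^N(0)).
\]

\begin{lemma}\label{lem:initial}
We have $\mu_0^N\rightharpoonup f_0$ in probability. In $L^1(\PP)$, we have $\br{\mu_0^N,|v|^2}\to3$ and $Z_N\to\cH(f_0)$.
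In particular, the probability of
\[
\Omega_N=\big\{\br{\mu_0^N,|v|^2}\le4,\ Z_N\le\cH(f_0)+1\big\}
\]
tends to one.
\end{lemma}

\begin{proof}
The first claim follows from convergence of the two-particle marginals.
Weak convergence and convergence of second moments make $|v_1^N(0)|^2$ uniformly integrable, which gives the second.

For the third, take $\zeta\in C_b(\R^3)$ with $\int\ee^\zeta\cM=1$, and put $W=\br{\mu_0^N,\zeta}-Z_N$.
Since $\E\ee^{NW}\le1$, we have $\E W_+\le1/N$.
Since $\E Z_N=\cH_N(F_0^N)$,
\[
\E|W|=2\E W_+-\E W\longrightarrow\cH(f_0)-\br{f_0,\zeta}.
\]
Thus $\limsup\E|Z_N-\cH(f_0)|\le2(\cH(f_0)-\br{f_0,\zeta})$.
By the variational formula for relative entropy, the right side can be made arbitrarily small.
\end{proof}

Let $\nu_s^N=\frac1{N(N-1)}\sum_{i\ne j}\delta_{(v_i^N(s),v_j^N(s))}$.
For a bounded symmetric function $U(s,v,w)$, let $S_t(U)$ be $N^{-1}$ times the sum of the increments $[U]$ of the colliding pair, over all collisions in $[0,t]$.
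In particular, $S_t(\varphi^\oplus)=\br{\mu_t^N-\mu_0^N,\varphi}$. Set
\[
B_t(U)=\int_0^t\br{\nu_s^N,K_NU}\md s,\qquad R_t(U)=\int_0^t\br{\nu_s^N,\ee^{-U}K_N\ee^U}\md s .
\]
The jump rates are bounded, so $S_t-B_t$ and $\exp(N(S_t-R_t))$ are martingales for every initial state. Doob's inequality gives
\begin{equation}\label{eq:Doob}
\E\Big[\one_{\Omega_N}\sup_{t\le T}|S_t(U)-B_t(U)|^2\Big]\le\frac4N\,\E\Big[\one_{\Omega_N}\int_0^T\Big\langle\nu_s^N,\int[U]^2\md\beta_N\Big\rangle\md s\Big].
\end{equation}
Reversing time in both the path and $U$ changes the sign of $S_t$ and preserves $R_t$. Therefore
\begin{equation}\label{eq:backward}
\E\Big[\Phi(\bm v^N(t))\exp\big(-N(S_t(U)+R_t(U)+Z_N)\big)\Big]\le1
\qquad\text{if }\Phi\ge0,\ \int\Phi\,\cM^{\otimes N}=1 .
\end{equation}

Let $\cU$ be the set of symmetric functions in $C_c^\infty([0,\infty)\times\{v\ne w\})$.
For $U\in\cU$, (K1) and \eqref{eq:Taylor} give $K_NU\to\cA U$ and $\ee^{-U}K_N\ee^U\to\cA U+\Gamma(U)$ uniformly.
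Together with \eqref{eq:Doob}, this yields
\begin{equation}\label{eq:LLN}
S_t(U)-\int_0^t\br{(\mu_s^N)^{\otimes2},\cA U}\md s\to0,\qquad
R_t(U)-\int_0^t\br{(\mu_s^N)^{\otimes2},\cA U+\Gamma(U)}\md s\to0
\end{equation}
in probability, uniformly for $t\le T$.
The next lemma deals with close collisions.

\begin{lemma}\label{lem:near}
Let $\varphi\in C_c^\infty(\R^3)$, $0<\varepsilon<1$, and $U=\omega(r)\varphi^\oplus$ with $0\le\omega\le\one_{[0,\varepsilon]}$.
There is $C$, independent of $N$, $\varepsilon$ and $\omega$, such that
\[
\PP\Big(\Omega_N\cap\Big\{\sup_{t\le T}|S_t(U)|>C\sqrt\varepsilon\Big\}\Big)\le4\ee^{-N}.
\]
\end{lemma}

\begin{proof}
Put $V=\pm\varepsilon^{-1/2}U$ and $y=\cH(f_0)+2$.
By \eqref{eq:Taylor} and \eqref{eq:phiplus}, $|[V]|\le C\varepsilon^{-1/2}r^2\sin\theta\,\one_{r\le\varepsilon}\le C$.
Hence (K2) gives
\[
\big|\ee^{-V}K_N\ee^V-K_NV\big|\le C\varepsilon^{-1}\sup_{r\le\varepsilon}r^{\gamma+4}\le C .
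\]
Apply the maximal inequality to the exponential martingales of the stationary process and of its reversal on $[0,T]$.
For each sign, each of the events
\[
\sup_{t\le T}\big(S_t-R_t\big)(V)>y,\qquad\sup_{t\le T}\big(-(S_T-S_t)-(R_T-R_t)\big)(V)>y
\]
has $\widehat\PP$-probability at most $\ee^{-Ny}$.
Its intersection with $\Omega_N$ therefore has $\PP$-probability at most $\ee^{-N}$.
Outside these four events, for all $t\le T$,
\[
|(S_t-B_t)(U)|\le C\sqrt\varepsilon,\qquad|(S_T+B_T)(U)-(S_t+B_t)(U)|\le C\sqrt\varepsilon .
\]
Using the second bound at times $0$ and $t$ gives $|(S_t+B_t)(U)|\le2C\sqrt\varepsilon$.
Combining this with the first bound eliminates $B_t$.
\end{proof}

\subsection{Large relative velocities}

\begin{lemma}\label{lem:far}
For every $T>0$,
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\E\Big[\one_{\Omega_N}\int_0^T\br{\nu_s^N,\lambda_N(r)r^2\one_{r>R}}\md s\Big]=0 .
\]
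If $\gamma>0$, take $m\in(2,4]$ without loss of generality, and put $\varpi_N(v)=\min\{\br v^\gamma,\Lambda_N\}$. Then
\begin{equation}\label{eq:hardmoment}
\sup_N\E\Big[\one_{\Omega_N}\int_0^T\br{\mu_s^N,\varpi_N\br v^m}\md s\Big]<\infty .
\end{equation}
\end{lemma}

\begin{proof}
For $\gamma<0$, use $\lambda_Nr^2\one_{r>R}\le CR^\gamma r^2$ and conservation of energy.

For $\gamma\ge0$ we use a Povzner inequality.
Put $\bar s=(|v|^2+|w|^2)/2$.
Given $\theta$, the variable $|v'|^2=\bar s+r\,x\cdot e'$ has mean $\cos\theta\,|v|^2+(1-\cos\theta)\bar s$ and variance $\frac12|v\times w|^2\sin^2\theta$, and likewise for $|w'|^2$.
Let $\psi$ be convex with $\psi''$ bounded, and take $\theta\le\pi/2$.
Expand $\psi$ around these means, then use convexity and $1-\cos\theta\ge\frac12\sin^2\theta$. This gives
\begin{equation}\label{eq:Povzner}
K_N\big(\psi(|\cdot|^2)^\oplus\big)\le\frac{\lambda_N}2\Big(\|\psi''\|_\infty|v|^2|w|^2-\big[\psi(|v|^2)+\psi(|w|^2)-2\psi(\bar s)\big]\Big).
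\end{equation}
On $\Omega_N$ the process stays in a compact set, so Dynkin's formula applies.

If $\gamma=0$, we obtain $\E[\one_{\Omega_N}\br{\mu_t^N,\Psi_R}]\le\E\Psi_R(v_1^N(0))+Ct/R^2$.
The claim follows from \eqref{eq:PsiR} and the uniform integrability of $|v_1^N(0)|^2$.

If $\gamma>0$, take $\psi(s)=(1+s)^{m/2}$.
Treating separately the cases where $\br v$ and $\br w$ are comparable and where they are not, we see that the square bracket in \eqref{eq:Povzner} is at least $c(\br v^m+\br w^m)-C\br v^2\br w^2$.
By (K2), $\lambda_N\le C(\varpi_N(v)+\varpi_N(w))$, and $\lambda_N\ge c\varpi_N(v)$ if $|v|\ge8$ and $|w|\le4$.
On $\Omega_N$, at least $3N/4$ particles satisfy $|w|\le4$. Thus, on $\Omega_N$,
\[
\big\langle\nu_s^N,K_N(\br\cdot^m)^\oplus\big\rangle\le C\br{\mu_s^N,\varpi_N\br v^2}-c\br{\mu_s^N,\varpi_N\br v^m\one_{|v|\ge8}}\le C'-\tfrac c2\br{\mu_s^N,\varpi_N\br v^m}.
\]
This proves \eqref{eq:hardmoment}.
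Finally, $\lambda_Nr^2\one_{r>R}\le CR^{2-m}(\varpi_N\br\cdot^m)^\oplus$.
\end{proof}

\subsection{Coercivity of the dissipation}

Put $\bar\gamma=\min\{\gamma,0\}$ and, for $\xi\in\R^3$,
\[
|\xi|_v^2=\br v^{\bar\gamma}\big(|\xi|^2+|v\times\xi|^2\big).
\]
The norms $|\cdot|_v$ and $|\cdot|_x$ are uniformly equivalent when $|v-x|$ is bounded.
Recall that $\xi\cdot a(z)\xi=|z|^\gamma|z\times\xi|^2$.

\begin{lemma}\label{lem:coercive}
Let $g\in\cP_*$ with $\cH(g)\le H$, and let $X$ be a measurable field with $\cD_g(X)<\infty$.
There are $b_0\in\R^3$ and $b_1\in\R$ such that
\begin{equation}\label{eq:rigid}
\int g\,|X-b_0-b_1v|_v^2\le C\cD_g(X).
\end{equation}
Moreover,
\begin{equation}\label{eq:coercive}
\int g\,|X|_v^2\le C\Big(\cD_g(X)+\Big|\int\chi gX\Big|^2+\Big|\int\chi g\,v\cdot X\Big|^2\Big).
\end{equation}
The constant depends only on $H$ and $\gamma$.
\end{lemma}

\begin{proof}
We have $g(B_3)\ge2/3$, and the entropy bound makes $g$ uniformly small on sets of small measure.
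So, for some $c=c(H)>0$, the compact set of triples $(w_1,w_2,w_3)\in\overline{B_3}^{\,3}$ spanning a triangle of area at least $c$ has $g^{\otimes3}$-measure at least $c$.
Put $d(v,w)=r^\gamma|(v-w)\times(X(v)-X(w))|^2$. The function
\[
\sum_k\int g(v)d(v,w_k)\md v+\sum_{k<l}d(w_k,w_l)
\]
has mean $6\cD_g(X)$ under $g^{\otimes3}$.
Fix one of these triangles at which it is at most $C\cD_g(X)$.

Consider the linear map $(X_1,X_2,X_3)\mapsto((w_k-w_l)\times(X_k-X_l))_{k<l}$.
On its kernel, each $X_k-X_l$ is a multiple of $w_k-w_l$.
Summing around the triangle shows that the three multiples agree.
Thus the kernel consists of the triples $X_k=b_0+b_1w_k$.
The rank is constant, so the least nonzero singular value is bounded below on our compact set.
Hence there are $b_0,b_1$ such that $\widetilde X=X-b_0-b_1v$ satisfies $|\widetilde X(w_k)|^2\le C\cD_g(X)$ for all $k$.
Replacing $X$ by $\widetilde X$ does not change $d$. Therefore
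\[
\int g\sum_k\min\{1,|v-w_k|^\gamma\}\,|(v-w_k)\times\widetilde X(v)|^2\md v\le C\cD_g(X)\big(1+M_2(g)\big).
\]

We claim that the sum under the integral is at least $c|\widetilde X(v)|_v^2$.
If $v$ is very close to one vertex, the other two vectors $v-w_k$ are uniformly independent, and the claim follows.
Otherwise all three weights are at least $c\br v^{\bar\gamma}$.
The differences $(w_k-w_l)\times\widetilde X$ then control $|\widetilde X|$, after which any one term controls $|v\times\widetilde X|$.
This proves \eqref{eq:rigid}.

Since $g$ does not concentrate,
\[
c(|b_0|^2+b_1^2)\le\int\chi g\,|b_0+b_1v|^2=\int\chi g\,(b_0+b_1v)\cdot(X-\widetilde X).
\]
This bounds $|b_0|^2+b_1^2$ by the right side of \eqref{eq:coercive}.
To finish, use $|b_0+b_1v|_v^2\le C(|b_0|^2+b_1^2)\br v^2$.
\end{proof}

For $\gamma<0$ and a function $h\ge0$, put
\[
J(h)=\sup_x\int|x-v|^\gamma h(v)\md v\quad(\gamma>-3),\qquad J(h)=\|h\|_\infty\quad(\gamma=-3).
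\]

\begin{corollary}\label{cor:coercive}
For $g\in\cP_*$ with $\cH(g)\le H$ and $D(g)<\infty$,
\begin{equation}\label{eq:Hardy}
\int|\nabla\sqrt g|_v^2\le C(1+D(g)),\qquad\int_{|v-x|\le1}\frac{g(v)}{|v-x|^2}\md v\le C\br x^{-\bar\gamma}(1+D(g)).
\end{equation}
If $\gamma\in(-2,0)$, then also $J(g)\le C(1+D(g))$.
\end{corollary}

\begin{proof}
For the first bound, take $X=\nabla\log g$ in \eqref{eq:coercive} and integrate by parts.
The second follows from Hardy's inequality with a cutoff.

Let $\gamma\in(-2,0)$, and let $\perp$ denote projection onto a plane orthogonal to $x$.
At bounded distance from $x$ we have $|\xi|_v^2\ge c\br x^{\gamma+2}|\xi_\perp|^2\ge c|\xi_\perp|^2$.
Also $|v-x|^\gamma\le|(v-x)_\perp|^\gamma$, which lies in $L^s_{\rm loc}(\R^2)$ for some $s>1$.
Apply the two-dimensional Sobolev embedding on the slices of a unit cylinder around $x$, and integrate along its axis.
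This bounds $\int_{|v-x|\le1}|v-x|^\gamma g$ by $C\int(g+|\nabla\sqrt g|_v^2)$.
\end{proof}

\section{Tightness of empirical measures}\label{sec:tight}

For $0<\varepsilon<1$, choose $\omega_\varepsilon\in C_c^\infty((0,\infty))$ with $\one_{[\varepsilon,1/\varepsilon]}\le\omega_\varepsilon\le1$.

\begin{proposition}\label{prop:tight}
For $\varphi\in C_c^\infty(\R^3)$ and $T,\delta>0$,
\begin{equation}\label{eq:approx}
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\PP\Big(\sup_{t\le T}\Big|\br{\mu_t^N-\mu_0^N,\varphi}-\int_0^t\br{(\mu_s^N)^{\otimes2},\omega_\varepsilon\cA\varphi^\oplus}\md s\Big|>\delta\Big)=0 .
\end{equation}
The laws of $\mu^N$ are tight in the Skorokhod space of $\cP(\R^3)$-valued paths on $[0,\infty)$, and all limit laws are carried by continuous paths.
\end{proposition}

\begin{proof}
Split $S_t(\varphi^\oplus)$ according to $1=\omega_\varepsilon+(1-\omega_\varepsilon)\one_{r<1}+(1-\omega_\varepsilon)\one_{r>1}$.
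On $[0,T]$, the function $\omega_\varepsilon\varphi^\oplus$ agrees with an element of $\cU$, so \eqref{eq:LLN} applies to the first piece.
Lemma~\ref{lem:near} applies to the second.
For the third piece $U$, \eqref{eq:Taylor} and \eqref{eq:phiplus} give
\[
|K_NU|+\int[U]^2\md\beta_N\le C\lambda_Nr^2\one_{r>1/\varepsilon}.
\]
It is therefore negligible by Lemma~\ref{lem:far} and \eqref{eq:Doob}. This proves \eqref{eq:approx}.

For fixed $\varepsilon$, the time integral in \eqref{eq:approx} is Lipschitz in $t$ with a deterministic constant.
Hence the real processes $\br{\mu^N,\varphi}$ are tight, with continuous limits.
On $\Omega_N$, the path $\mu^N$ stays in the weakly compact set $\{\br{\mu,|v|^2}\le4\}$.
Jakubowski's criterion \cite[Theorem~3.1]{Jak} gives tightness, and a countable separating family of test functions gives continuity of the limits.
\end{proof}

\section{Identification of the Landau limit}\label{sec:identify}

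We need a Donsker--Varadhan formula for the dissipation.

\begin{lemma}\label{lem:DV}
For a weakly continuous path of probability densities $g$,
\[
\int_0^tD(g_s)\md s=\sup_{U\in\cU}\Big(-\int_0^t\br{G_s,2\cA U+\Gamma(U)}\md s\Big).
\]
\end{lemma}

\begin{proof}
We first check that $D(g)=4\iint\Gamma(\sqrt G)$, where the spherical gradient is taken in distributions on $\{v\ne w\}$.
This is clear if $u=\sqrt g\in H^1_{\rm loc}$.
Conversely, suppose that $(v-w)\times(\nabla_v-\nabla_w)(u\otimes u)$ is locally square integrable off the diagonal.
Test it in $w$ against a bump $\zeta\ge0$ concentrated near a point of the support of $g$.
We find that $(v-w_\zeta)\times\nabla u\in L^2_{\rm loc}$ outside the support of $\zeta$, where $w_\zeta=\int w\zeta u/\int\zeta u$.
Near any given $v$, two bumps can be chosen so that the vectors $v-w_\zeta$ are independent.
Hence $u\in H^1_{\rm loc}$.

Call the supremum $\Sigma(G)$.
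Integrating by parts and completing the square gives $\Sigma(G)\le\int_0^tD$.
For the converse, let $P_\tau=\ee^{\tau\Delta_{\Sp^2}}$ act on $e$, and put $G^\tau=P_\tau G$.
The operator $P_\tau$ preserves $\cU$, commutes with $\cA$, and satisfies $\Gamma(P_\tau U)\le P_\tau\Gamma(U)$.
Thus $\Sigma(G^\tau)\le\Sigma(G)$.

Let $E$ be a compact set of parameters $(s,x,r)$, with $s\le t$ and $r>0$, on which the spherical mean of $G$ is bounded.
For $\delta>0$, the function $U=\one_E\log(G^\tau+\delta)$ is symmetric and bounded, together with each of its spherical derivatives.
By mollification in $(s,x,r)$ and dominated convergence, it may be used in $\Sigma(G^\tau)$. This gives
\[
\Sigma(G)\ge\int_0^t\!\iint\one_E\Big(\frac{2\Gamma(G^\tau)}{G^\tau+\delta}-\frac{G^\tau\Gamma(G^\tau)}{(G^\tau+\delta)^2}\Big)\ge\int_0^t\!\iint\one_E\frac{\Gamma(G^\tau)}{G^\tau+\delta}.
\]
Let $\delta\to0$, let $E$ exhaust almost all parameters, and then let $\tau\to0$.
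Since $\sqrt{G^\tau}\to\sqrt G$ in $L^2$, lower semicontinuity finishes the proof.
\end{proof}

\begin{proposition}\label{prop:identify}
Every limit law $\pi$ of $\mu^N$ is carried by H-solutions starting from $f_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:initial}, $\pi$-almost every path $g$ satisfies $g_0=f_0$ and $\br{g_t,|v|^2}\le3$ for all $t$.
If $\gamma>0$, then \eqref{eq:hardmoment} and Fatou's lemma give $M_{2+\gamma}(g)\in L^1_{\rm loc}$ almost surely.

\emph{Step 1. The entropy inequality.}
Fix $t$, $U\in\cU$, and $\zeta\in C_b$ with $\int\ee^\zeta\cM=1$.
Take $\Phi=(\ee^\zeta)^{\otimes N}$ in \eqref{eq:backward}. For every $\delta>0$,
\[
\PP\big(\br{\mu_t^N,\zeta}-S_t(U)-R_t(U)>Z_N+\delta\big)\le\ee^{-N\delta}.
\]
By \eqref{eq:LLN} and Lemma~\ref{lem:initial}, $\pi$-almost surely
\[
\br{g_t,\zeta}-\int_0^t\br{G_s,2\cA U+\Gamma(U)}\md s\le\cH(f_0).
\]
This condition defines a closed set of continuous paths.
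It therefore holds on the support of $\pi$, for all $t,U,\zeta$ simultaneously.
Taking $U=0$ and optimizing in $\zeta$ shows that each $g_t$ is a density.
Optimizing also in $U$ gives \eqref{eq:EI}, by Lemma~\ref{lem:DV}.

\emph{Step 2. The equation.}
By \eqref{eq:approx}, the integral $\int_0^t\br{G_s,\omega_\varepsilon\cA\varphi^\oplus}\md s$ tends to $\br{g_t-f_0,\varphi}$ in $\pi$-probability as $\varepsilon\to0$.
It equals
\[
-2\int_0^t\iint\omega_\varepsilon r^\gamma\sqrt{G_s}\;\nabla_{\Sp^2}\sqrt{G_s}\cdot\nabla_{\Sp^2}\varphi^\oplus .
\]
By Step~1 and \eqref{eq:phiplus}, dominated convergence shows that this tends to the right side of \eqref{eq:weak}.
Countably many choices of $t$ and $\varphi$ then give \eqref{eq:weak} in general.

\emph{Step 3. Conservation.}
Linear test functions give conservation of momentum.
For a radial function $\varphi=\psi(|v|^2)$,
\begin{equation}\label{eq:radial}
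(v-w)\times\big(\nabla\varphi(v)-\nabla\varphi(w)\big)=2\big(\psi'(|v|^2)-\psi'(|w|^2)\big)\,v\times w .
\end{equation}
Take $\psi(s)=R^2\psi_0(s/R^2)$, where $\psi_0$ is smooth, compactly supported, and equal to $s$ near $0$.
The integrand of $\cD_g(\nabla\varphi)$ tends to zero pointwise as $R\to\infty$.
It is at most $CGr^\gamma|v|^2|w|^2$ for $r\ge1$, and at most $CG|w|^2$ for $r\le1$.
These bounds are integrable in $(s,v,w)$, so the energy is conserved.
\end{proof}

\section{Uniqueness and proof of the main theorem}\label{sec:main}

We use the following published results.
They concern weak solutions of constant finite energy in the usual sense, that is, with the right side of \eqref{eq:forms} in the weak formulation.
\begin{itemize}
\item[(U1)] If $\gamma=0$, such solutions are unique \cite{Vil98M}.
If $\gamma\in(0,1]$ and the datum has a moment of order greater than $2$, they are unique among those with $M_{2+\gamma}\in L^1_{\rm loc}$ \cite[Theorems~2 and~8]{FH}.
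\item[(U2)] If $\gamma\in(-3,0)$ and $g,\tilde g$ have densities with $J(g),J(\tilde g)\in L^1(s,t)$, then \cite[Theorem~1.3]{FG}
\[
W_2^2(g_t,\tilde g_t)\le W_2^2(g_s,\tilde g_s)\exp\Big(C_\gamma\int_s^t\big(J(g_u)+J(\tilde g_u)\big)\md u\Big).
\]
\item[(U3)] If $\gamma=-3$, $J(g)\in L^1(0,T)$, $\sup_n\int_0^TJ(g^n_t)\md t<\infty$ and $W_2(g_0^n,g_0)\to0$, then $W_2(g_t^n,g_t)\to0$ for $t\le T$ \cite[Theorem~2]{Fou}.
\end{itemize}
In each case the stated bounds make $Gr^{\gamma+2}$ and $Gr^{\gamma+1}$ integrable.
By \eqref{eq:forms} and \eqref{eq:Aphi}, an H-solution with these bounds is then a weak solution, in both the symmetric and the unsymmetrized form.

For $1\le L\le\infty$, split the entropy density as $y\log y=\eta_L(y)+\Theta_L(y)$, where
\[
\eta_L(y)=\big(y\log(y/L)-y+L\big)\one_{y>L},\qquad\Theta_L'(y)=1+\log\min\{y,L\}.
\]
The next proposition is proved in Appendix~\ref{app:chain}, and the one after it in Section~\ref{sec:soft}.

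\begin{proposition}\label{prop:chain}
Let $g$ be an H-solution and $1\le L\le\infty$.
If $\gamma<-2$, assume that $L<\infty$ and that $M_m(g_t)$ is locally bounded in $t$ for some $m>|\gamma|p_\gamma$.
Then, for $0\le s\le t$,
\[
\int\Theta_L(g_t)-\int\Theta_L(g_s)=-\frac14\int_s^t\cD_{g_u}\big(\nabla\log g_u,\one_{g_u<L}\nabla\log g_u\big)\md u .
\]
In particular, for $\gamma\ge-2$ every H-solution satisfies \eqref{eq:EI} with equality.
\end{proposition}

\begin{proposition}\label{prop:soft}
Let $\gamma\in[-3,-2]$, and let $f_0$ be as in Theorem~\ref{thm:main}.
At most one H-solution starts from $f_0$, and it satisfies \eqref{eq:EI} with equality.
\end{proposition}

We also need relaxation to equilibrium.
Rates are known under higher moment assumptions \cite{CDH}.
With finite energy alone, the point is to prevent energy from escaping to infinity.
For the Boltzmann equation this question was studied in \cite{CCL}.

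\begin{lemma}\label{lem:relax}
Every H-solution $g$ satisfies $\liminf_{t\to\infty}\cH(g_t)=0$.
\end{lemma}

\begin{proof}
Since $\int_0^\infty D(g_t)\md t<\infty$, there are $t_n\to\infty$ with $t_nD(g_{t_n})\to0$.
Write $g^n=g_{t_n}$. We first find $R_n\to\infty$ such that
\begin{equation}\label{eq:Rn}
\br{g^n,\Psi_{R_n}}\to0,\qquad R_n^{-\bar\gamma}D(g^n)\to0 .
\end{equation}
If $\gamma\ge0$, any sufficiently large $R_n$ will do.

Let $\gamma<0$ and $R\ge1$. We estimate the integrand of $\cD_{g_t}(\nabla\Psi_R)$ using \eqref{eq:radial}.
For $r\ge R$ it is at most $CGR^\gamma|v|^2|w|^2$.
For $r\le R$ it vanishes unless $\max\{|v|,|w|\}\ge R$, and it is then at most
\[
CG\,r^\gamma(r/R)^2\,r^2\min\{|v|,|w|\}^2\le CGR^\gamma|v|^2|w|^2 .
\]
So $\cD_{g_t}(\nabla\Psi_R)\le CR^\gamma$.
Testing \eqref{eq:weak} with $\Psi_R-|v|^2$ and using conservation of energy gives
\[
\br{g_t,\Psi_R}\le\br{g_0,\Psi_R}+CR^{\gamma/2}\int_0^tD(g_s)^{1/2}\md s .
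\]
The last integral is $o(\sqrt t)$ because $D$ is integrable.
Hence $R_n=t_n^{1/|\gamma|}$ satisfies \eqref{eq:Rn}.

By \eqref{eq:rigid} and \eqref{eq:Rn}, there are fields $X_n=\nabla\log g^n-b_0^n-b_1^nv$ with $\int\chi_{R_n}g^n|X_n|^2\to0$.
Thus $\int\chi_{R_n}g^nX_n\to0$ and $\int\chi_{R_n}g^n\,v\cdot X_n\to0$.
By \eqref{eq:PsiR} and \eqref{eq:Rn}, the mass, mean and second moment of $\chi_{R_n}g^n$ tend to $1$, $0$ and $3$.
After integration by parts, the two limits become
\[
(1+o(1))\,b_0^n+o(1)\,b_1^n=o(1),\qquad o(1)\cdot b_0^n+(3+o(1))\,b_1^n=-3+o(1).
\]
So $b_0^n\to0$ and $b_1^n\to-1$, and therefore $\nabla g^n+vg^n\to0$ in $L^1_{\rm loc}$.

By \eqref{eq:Hardy}, $\sqrt{g^n}$ is bounded in $H^1_{\rm loc}$.
With the energy bound, $(g^n)$ is relatively compact in $L^1$, and its only possible limit is $\cM$.
Sobolev's inequality and \eqref{eq:Hardy} also bound $\int(g^n)^3\br v^{-9}$.
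Interpolation with the energy then bounds $g^n$ in $L^{15/11}$.
These bounds give $\int g^n\log g^n\to\int\cM\log\cM$.
Since $g^n\in\cP_*$, we conclude that $\cH(g^n)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1. The limit equation.}
Propositions~\ref{prop:tight} and~\ref{prop:identify} provide an H-solution $f$.
It is unique by (U1) if $\gamma\ge0$, by Corollary~\ref{cor:coercive} and (U2) if $\gamma\in(-2,0)$, and by Proposition~\ref{prop:soft} if $\gamma\le-2$.
Propositions~\ref{prop:chain} and~\ref{prop:soft} give equality in \eqref{eq:EI}.
Hence $\cH(f_t)$ is continuous and nonincreasing, and it tends to zero by Lemma~\ref{lem:relax}.

Every limit law of $\mu^N$ is $\delta_f$.
So $\mu_t^N\rightharpoonup f_t$ in probability, locally uniformly in $t$.
By exchangeability, $F_{t_N}^{k|N}\rightharpoonup f_t^{\otimes k}$ whenever $t_N\to t<\infty$.

\emph{Step 2. Entropy.}
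Take $\Phi=F_t^N/\cM^{\otimes N}$ and $U\in\cU$ in \eqref{eq:backward}.
Jensen's inequality and $\E S_t(U)=\E B_t(U)$ give
\[
\cH_N(F_t^N)\le\cH_N(F_0^N)+\E\big[B_t(U)+R_t(U)\big].
\]
The right side tends to $\cH(f_0)+\int_0^t\br{f_s^{\otimes2},2\cA U+\Gamma(U)}\md s$.
By Lemma~\ref{lem:DV} and the entropy identity, $\limsup\cH_N(F_t^N)\le\cH(f_t)$.
Conversely, relative entropy is superadditive:
\begin{equation}\label{eq:super}
k\lfloor N/k\rfloor\,\cH_k(F_t^{k|N})\le N\cH_N(F_t^N).
\end{equation}
The case $k=1$ and lower semicontinuity give $\liminf\cH_N(F_t^N)\ge\cH(f_t)$.

The functions $t\mapsto\cH_N(F_t^N)$ are nonnegative, and they are nonincreasing because $\cM^{\otimes N}$ is invariant.
They converge pointwise to a continuous function that vanishes at infinity.
Such convergence is uniform on $[0,\infty)$, which proves assertion~3.

\emph{Step 3. Marginals.}
For probability densities $P,Q$ on $\R^{3k}$ of finite relative entropy, Pinsker's inequality gives
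\[
\tfrac14\|P-Q\|_1^2\le k\big(\cH_k(P)+\cH_k(Q)-2\cH_k(\tfrac{P+Q}2)\big).
\]
By lower semicontinuity, if $P_n\rightharpoonup Q$ and $\limsup\cH_k(P_n)\le\cH_k(Q)<\infty$, then $P_n\to Q$ in $L^1$.
With $f_\infty=\cM$, it follows that $t\mapsto f_t$ is continuous from $[0,\infty]$ to $L^1$.

Suppose that $t_N\to t\in[0,\infty]$ along a subsequence.
Assertion~3 and \eqref{eq:super} give $\limsup\cH_k(F_{t_N}^{k|N})\le\cH(f_t)$.
Hence $F_{t_N}^{k|N}\to f_t^{\otimes k}$ in $L^1$.
For $t<\infty$ this uses the weak convergence from Step~1, and for $t=\infty$ it is Pinsker's inequality.
Compactness of $[0,\infty]$ proves assertion~2.

\emph{Step 4. Wasserstein distance.}
Let $d_{\rm w}$ metrize weak convergence through countably many bounded test functions.
Assertion~2 with $k=2$ gives $\sup_t\E\,d_{\rm w}(\mu_t^N,f_t)\to0$.
The set $\{f_t:t\in[0,\infty]\}$ is weakly compact and has constant energy.
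So $W_2(\mu,f_t)$ is small, uniformly in $t$, as soon as $d_{\rm w}(\mu,f_t)+|\br{\mu,|v|^2}-3|$ is small.
Also $W_2^2(\mu_t^N,f_t)\le2\br{\mu_0^N,|v|^2}+6$, which is uniformly integrable by Lemma~\ref{lem:initial}.
Together with Step~1, this proves both parts of assertion~1.
\end{proof}

\section{Regularity for very soft potentials}\label{sec:soft}

We now prove Proposition~\ref{prop:soft}.
In this section $\gamma\in[-3,-2]$ and $g$ is an H-solution.
Constants may depend on an upper bound for $\cH(g_0)$.
When $\gamma<-2$, we fix $p,m$ as in \eqref{eq:pm} and assume $M_m(g_0)<\infty$.
The first lemma is standard; compare \cite[Lemma~8]{CDH} and \cite[Lemma~6.1]{Du}.

\begin{lemma}\label{lem:moment}
If $\gamma<-2$, then $M_m(g_t)\le M_m(g_0)\,\ee^{C(1+t)}$.
\end{lemma}

\begin{proof}
The bounded functions $\varphi_R=\br v^m\br{v/R}^{-m}$ satisfy $|\nabla^j\varphi_R|\le C\br v^{-j}\varphi_R$ for $j=1,2$, uniformly in $R\ge1$.
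By \eqref{eq:Aphi},
\[
|\cA\varphi_R^\oplus|\le C\varphi_R^\oplus+Cr^{-1}\one_{r\le1}\br v^{-2}\varphi_R(v).
\]
The energy bound gives $\int_{r\le1}g(w)\md w\le C\br v^{-2}$.
By \eqref{eq:Hardy} and the Cauchy--Schwarz inequality, $\int_{r\le1}r^{-1}g(w)\md w\le C\br v^{1/2}(1+D(g))^{1/2}$.
Thus \eqref{eq:forms} applies, and $\frac{\md}{\md t}\br{g_t,\varphi_R}\le C(1+D(g_t))\br{g_t,\varphi_R}$.
Apply Gr\"onwall's lemma and let $R\to\infty$.
\end{proof}

For $1\le L<\infty$, define
\begin{gather*}
E_L(t)=\int\eta_L(g_t),\qquad u_L=(\sqrt g-\sqrt L)_+,\qquad\ell_L(t)=1+J(\min\{g_t,L\}),\\
\cE(u)=\int\big(|\nabla u|_v^2+u^2\big),\qquad\Delta(s,t)=\cH(g_s)-\cH(g_t)-\int_s^tD(g_{t'})\md t'.
\end{gather*}
We have $u_L^2\le\eta_L(g)$, $u_L^2\le(g-L)_+$ and $\ell_L\le CL$.
Inequality \eqref{eq:EI} says that $\Delta(0,t)\ge0$.
It gives no sign for $\Delta(s,t)$ when $s>0$.

\begin{lemma}\label{lem:level}
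For $0\le s\le t$ and $L\ge1$, with $c,C>0$ independent of $L$,
\begin{equation}\label{eq:level}
\Delta(s,t)+E_L(t)+c\int_s^t\cE(u_L)\le E_L(s)+C\int_s^t\ell_L\int(g-L)_+ .
\end{equation}
\end{lemma}

\begin{proof}
Put $X=\one_{g>L}\nabla\log g$ and $Y=\one_{g<L}\nabla\log g$, so that $X+Y=\nabla\log g$ almost everywhere.
The energy is constant, so Proposition~\ref{prop:chain} gives
\[
\Delta(s,t)+E_L(t)-E_L(s)=-\frac14\int_s^t\big(\cD_g(X)+\cD_g(X,Y)\big).
\]
Write $g^+=(g-L)_+$ and $g^-=\min\{g,L\}$, so that $gX=\nabla g^+$ and $gY=\nabla g^-$.
Apply \eqref{eq:coercive} to $X$ and integrate by parts in its last two terms.
Since $g|X|_v^2=4|\nabla u_L|_v^2$ and $\int g^+\le1$, we get $\cE(u_L)\le C\cD_g(X)+C\int g^+$.

The fields $X$ and $Y$ are carried by disjoint sets. Hence
\[
-\cD_g(X,Y)=2\iint\nabla g^+(v)\cdot a(v-w)\nabla g^-(w)\md v\md w,
\]
and this integral converges absolutely when $D(g)$ and $\cD_g(Y)$ are finite.
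That is the case at almost every time, by Appendix~\ref{app:chain}.
Insert $\chi_R(v)\chi_R(w)$ and integrate by parts, first in $w$ and then in $v$.
Since $g^-\in L^1\cap L^\infty$, its convolutions with $|a|$ and $|\nabla a|$ are bounded.
The terms containing $\nabla\chi_R$ are therefore $O(1/R)$.
The distribution $-\sum\partial_i\partial_ja_{ij}$ equals $2(\gamma+3)|z|^\gamma$ if $\gamma>-3$, and $8\pi\delta_0$ if $\gamma=-3$.
Letting $R\to\infty$ gives $-\cD_g(X,Y)\le CJ(g^-)\int g^+$.
\end{proof}

We use $\cE$ through the weighted Sobolev inequality
\begin{equation}\label{eq:Sobolev}
\Big(\int u^6\br v^{-2\kappa}\Big)^{1/3}\le C\cE(u),
\end{equation}
whose weight is the one found in \cite{JiE}.
To prove it, localize $u$ to unit balls.
This is harmless because $|\xi|_v\le|\xi|$ for $\gamma\le-2$.
On a ball centred at $x$, freeze the quadratic form $|\cdot|_x^2$, whose determinant is $\br x^{-2\kappa}$.
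Apply Sobolev's inequality after a linear change of variables, and sum over the balls.

We fix exponents $q$, $\kappa'>\kappa$ and $\delta\in(0,\frac23)$ with $\kappa'(\frac23-\delta)\ge\frac23\kappa$, and put $\sigma=\delta+q(\frac23-\delta)$.
\begin{itemize}
\item If $\gamma=-2$, then $\kappa=1$. We take $q=1$, $\kappa'=2$ and $\delta=\frac13$, so that $\sigma=\frac23$.
\item If $\gamma<-2$, then \eqref{eq:pm} allows us to take $q\in(p_\gamma,p)$ with $\kappa':=m\frac{p-q}{p-1}>\kappa$.
The condition $q>p_\gamma$ means that $\alpha:=1-\frac{q(3+\gamma)}3<\frac{2q}3$.
We take $\delta$ so small that also $\sigma>\alpha$.
\end{itemize}
Suppose that, at some time and for some $L\ge1$,
\begin{equation}\label{eq:Q}
\int\min\{g,L\}^q\br v^{\kappa'}\le Q,\qquad Q\ge1 .
\end{equation}
Then $\int_{g>L}\br v^{\kappa'}\le QL^{-q}$.
H\"older's inequality and \eqref{eq:Sobolev} give
\begin{equation}\label{eq:FK}
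\int u_L^2\le C(QL^{-q})^{2/3}\cE(u_L),\qquad\int u_L^{2+2\delta}\le C(QL^{-q})^{2/3-\delta}E_L^\delta\,\cE(u_L).
\end{equation}
If $\gamma<-2$, we also have
\begin{equation}\label{eq:ell}
\ell_L\le CQL^\alpha .
\end{equation}
This is trivial for $\gamma=-3$.
Otherwise, split the convolution at radius $L^{-q/3}$ and use H\"older's inequality outside, noting that $q<3/(3+\gamma)$.

\begin{proposition}\label{prop:local}
\textup{(a)} Let $\gamma<-2$ and $\|g_0\|_p+M_m(g_0)\le B$.
There are $\tau\in(0,1]$ and $C$, depending only on $B,\gamma,p,m$, such that
\[
\Delta(0,t)=0,\qquad\|g_t\|_p\le C,\qquad J(g_t)\le Ct^{-\alpha/\sigma}\qquad(0<t\le\tau).
\]

\textup{(b)} Let $\gamma=-2$. Then $J(g_t)$ is bounded away from $t=0$, and $tJ(g_t)\to0$ as $t\to0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Propagation of $L^p$ and the entropy identity.}
Let $\gamma<-2$ and $t\le1$.
Note that $B$ bounds $\cH(g_0)$ and, by Lemma~\ref{lem:moment}, also $M_m(g_t)$.
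For $n\ge1$, put
\[
y_n(t)=\sum_{j=0}^n2^{j(p-1)}E_{2^j}(t).
\]
This is a bounded function of $t$.
Summing a geometric series gives $y_n(0)\le C\|g_0\|_p^p$.
Since $\eta_L(y)\ge cy$ for $y\ge2L$, we also have
\begin{equation}\label{eq:yn}
\int\min\{g_t,2^n\}^p\le C(1+y_n(t)).
\end{equation}
Interpolating with $M_m$ shows that \eqref{eq:Q} holds for all $L\le2^n$, with $Q=C(1+y_n(t))$.

We have $(g-2L)_+\le Cu_L^2$. For $1\le j\le n$, \eqref{eq:FK} and \eqref{eq:ell} therefore give
\[
\ell_{2^j}\int(g-2^j)_+\le C(1+y_n)^2\,2^{-j(2q/3-\alpha)}\,\cE(u_{2^{j-1}}).
\]
Multiply \eqref{eq:level}, with $s=0$ and $L=2^j$, by $2^{j(p-1)}$, and sum over $0\le j\le n$.
At each time, the terms on the right with $2^{j(2q/3-\alpha)}\ge C'(1+y_n)^2$ are absorbed by the dissipation at level $j-1$, if $C'$ is large.
Each remaining term is at most $C2^{jp}$, so their sum is bounded by a power of $1+y_n$. Hence
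\[
2^{n(p-1)}\Delta(0,t)+y_n(t)\le y_n(0)+C\int_0^t(1+y_n(s))^{C}\md s,
\]
with $C$ independent of $n$.
Since $\Delta(0,t)\ge0$, the right side is bounded uniformly in $n$ on an interval $[0,\tau]$ that depends only on $B$.
Letting $n\to\infty$ gives $\Delta(0,t)=0$ and, by \eqref{eq:yn}, $\|g_t\|_p\le C$.

\emph{Step 2. The common setting.}
If $\gamma=-2$, take $\tau=1$; then $\Delta\equiv0$ by Proposition~\ref{prop:chain}.
In both cases, $\Delta(s,t)=0$ for $s\le t\le\tau$, and \eqref{eq:Q} holds on $[0,\tau]$ for all $L$ with a fixed $Q$.
We claim that
\begin{equation}\label{eq:ellstar}
\ell^*(L):=\sup_{t\le\tau}\ell_L(t)=o(L^\sigma)\qquad(L\to\infty).
\end{equation}
For $\gamma<-2$ this is \eqref{eq:ell}.
For $\gamma=-2$, use $J(h)\le C\|h\|_1^{1/3}\|h\|_\infty^{2/3}$ on the sets $\{g\le\sqrt L\}$ and $\{g>\sqrt L\}$ separately.
The second set carries mass at most $C/\log L$, by the entropy bound.
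Thus $\ell^*(L)\le CL^{1/3}+CL^{2/3}(\log L)^{-1/3}$ for $L\ge2$.

\emph{Step 3. De Giorgi iteration.}
Fix $t\le\tau$ and $L\ge1$. Put $L_j=(2-2^{-j})L$, $t_j=(1-2^{-j})t$, and
\[
A_j=\sup_{[t_j,t]}E_{L_j}+\int_{t_j}^t\cE(u_{L_j}).
\]
On $\{g>L_{j+1}\}$ we have $g\le C4^ju_{L_j}^2$. Hence
\[
\eta_{L_{j+1}}(g)+(g-L_{j+1})_+=g\log_+(g/L_{j+1})\le C^{j+1}L^{-\delta}u_{L_j}^{2+2\delta}.
\]
Apply \eqref{eq:level} at height $L_{j+1}$, average the starting time over $[t_j,t_{j+1}]$, and use \eqref{eq:FK}.
Apply it also at height $L$ from time $0$. We obtain
\[
A_{j+1}\le C^{j+1}\,\frac{1+t\ell^*(2L)}{tL^\sigma}\,A_j^{1+\delta},\qquad A_0\le C\big(1+t\ell^*(2L)\big).
\]
Take $L=(K/t)^{1/\sigma}$ with $K\ge1$.
By \eqref{eq:ellstar}, $t\ell^*(2L)\le1$ for $t\le\tau_K$.
For these $t$ we have $A_0\le2C$ and $A_{j+1}\le2C^{j+1}K^{-1}A_j^{1+\delta}$.
Fix $K$ so large that this forces $A_j\to0$. Then $g_t\le2L$, and so
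\[
J(g_t)\le\ell^*\big(2(K/t)^{1/\sigma}\big)\qquad(t\le\tau_K).
\]
After decreasing $\tau$, part (a) follows from \eqref{eq:ell}.
For $\gamma=-2$, \eqref{eq:ellstar} gives $tJ(g_t)\to0$.
In that case every time translate of $g$ is an H-solution with no larger entropy.
Applying the same bound to the translates proves the rest of (b).
\end{proof}

To continue the local bound, we use smooth solutions.
Let $\gamma<-2$, and let the datum lie in $\cP_*$ and have square root in $C_c^\infty$.
By \cite[Theorem~1.2]{GS} there is a global classical solution, which is positive and in the Schwartz class for $t>0$.
It is an H-solution with $\Delta\equiv0$.
The proof of Fisher monotonicity in \cite{GS} leaves unused a nonnegative term, formed from the derivatives along $v+w$.
This is the term $D_{par}$ in \cite[Section~3]{JiF}.
Keeping it gives, in our normalization,
\begin{equation}\label{eq:GS}
-\frac{\md}{\md t}I(g_t)\ge\frac14\sum_{i=1}^3\cD_{g_t}(\nabla\partial_i\log g_t).
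\end{equation}

\begin{lemma}\label{lem:Fisher}
These smooth solutions satisfy $I(g_t)\le C(1+1/t)$ for $0<t\le T$, where $C$ depends only on $T,\gamma,m$ and on bounds for $\cH(g_0)$ and $M_m(g_0)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:coercive} to $X=\nabla\partial_i\log g$.
After integration by parts, the two integrals on its right side are at most $C\int_{B_4}(g+|\nabla g|)|\nabla\log g|\le C(1+D)$.
We have $I=-\int g\sum_i\partial_i^2\log g$ and $m\ge|\gamma|$.
So \eqref{eq:GS} and Lemma~\ref{lem:moment} give
\[
I^2\le3M_{|\gamma|}(g)\int g\br v^\gamma|\nabla^2\log g|^2\le C\big(-I'+(1+D)^2\big).
\]
At each time, then, either $I\le C_1(1+D)$ or $(1/I)'\ge1/C_1$.

Suppose that $I(g_t)=A\ge2C_1$. By monotonicity, $I\ge A$ on $(0,t]$.
There the first alternative forces $D\ge A/(2C_1)$, so it holds on a set of measure at most $2C_1\cH(g_0)/A$.
The second holds on a set of measure at most $C_1/A$.
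Hence $t\le C/A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:soft}]
\emph{The case $\gamma=-2$.}
The entropy identity is part of Proposition~\ref{prop:chain}.
Here $a$ is an orthogonal projection, and \eqref{eq:weak} is the continuity equation with velocity field
\[
V(v)=-\frac12\int a(v-w)\big(\nabla\log g(v)-\nabla\log g(w)\big)g(w)\md w,\qquad\int g|V|^2\le D(g).
\]
Hence $W_2^2(g_s,f_0)\le s\cH(f_0)$, by \cite[Theorem~8.3.1]{AGS}.
Let $g,\tilde g$ be two H-solutions starting from $f_0$.
By (U2) on $[s,t]$ and Proposition~\ref{prop:local}(b),
\[
W_2^2(g_t,\tilde g_t)\le4s\,\cH(f_0)\exp\big(o(\log(1/s))\big)\longrightarrow0\qquad(s\to0).
\]

\emph{The case $\gamma<-2$.}
Cut off and mollify $\sqrt{f_0}$, and then normalize the mass, mean and energy of its square.
This gives $f_0^n\in\cP_*$ with $\sqrt{f_0^n}\in C_c^\infty$, converging to $f_0$ in $L^p$ and in $L^1(\br v^m\md v)$.
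Let $f^n$ be the corresponding smooth solutions, and fix $T>0$.

Proposition~\ref{prop:local} bounds $\|f_t^n\|_p$ on an initial interval independent of $n$.
At later times up to $T+1$, Lemma~\ref{lem:Fisher} and Sobolev's inequality bound $\|f_t^n\|_3$, and hence $\|f_t^n\|_p$.
With Lemma~\ref{lem:moment},
\[
B:=\sup_n\sup_{t\le T+1}\big(\|f_t^n\|_p+M_m(f_t^n)\big)<\infty .
\]
Let $\tau$ be the time given by Proposition~\ref{prop:local} for this $B$.
Since $\alpha<\sigma$, we have $\sup_n\int_s^{s+\tau}J(f_t^n)\md t<\infty$ for every $s\le T$.

Now let $g$ be any H-solution starting from $f_0$.
Suppose that, for some $s\le T$, we have $\Delta(0,s)=0$ and $f_s^n\to g_s$ in $W_2$. This is true for $s=0$.
The first condition makes $g_{s+\cdot}$ an H-solution.
The second gives $\|g_s\|_p+M_m(g_s)\le B$.
By Proposition~\ref{prop:local}, $\Delta(0,t)=0$ on $[s,s+\tau]$ and $J(g)\in L^1(s,s+\tau)$.
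By (U2) or (U3), $f_t^n\to g_t$ in $W_2$ on this interval.

After finitely many steps, $\Delta(0,t)=0$ and $g_t=\lim_nf_t^n$ for all $t\le T$.
The sequence $f^n$ does not depend on $g$, so $g$ is unique.
\end{proof}

\section{Discussion: the Landau master equation and open cases}\label{sec:discussion}

The Landau master equation is $\partial_tF^N=\frac2{N-1}\sum_{i<j}\cA_{ij}F^N$, where $\cA_{ij}$ is $\cA$ acting on $(v_i,v_j)$.
For fixed $N$, the MBC semigroups converge strongly in $L^2$ to its semigroup as $h\to0$ \cite[proof of Proposition~7.1]{Du}.
These semigroups contract $L^1$ and preserve the property of being supported in a centred ball.
The convergence therefore extends to $L^1$.

\begin{corollary}\label{cor:master}
For the initial data of Theorem~\ref{thm:main}, the solution of the Landau master equation satisfies $\sup_{t\ge0}\|F_t^{k|N}-f_t^{\otimes k}\|_1\to0$ for every $k$.
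\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} applies to the MBC process along every sequence $h_N\to0$.
Given $\varepsilon>0$, there are therefore $N_0$ and $h_0$ such that the supremum in assertion~2 is at most $\varepsilon$ for all $N\ge N_0$ and $h\le h_0$.
Let $h\to0$ with $N$ and $t$ fixed.
\end{proof}

Two questions are left open.
First, the proof uses compactness and gives no rate in $N$.
Second, for $\gamma<-2$ we do not reach data with only finite energy and entropy, nor the endpoint $p=p_\gamma$.
For such data, Propositions~\ref{prop:tight} and~\ref{prop:identify} still show that the empirical measures are tight and that all their limits are H-solutions.
Propagation of chaos would follow from uniqueness of H-solutions.

\appendix
\section{The chain rule for truncated entropies}\label{app:chain}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Let $\rho(x)=c\,\ee^{-\br x}$ have mass one, and let $\rho_\varepsilon=\varepsilon^{-3}\rho(\cdot/\varepsilon)$ for $\varepsilon\le\frac12$.
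Omitting the time variable, put $\xi=\nabla\log g$ and
\[
g_\varepsilon=\rho_\varepsilon*g,\qquad Y_\varepsilon=\nabla\big(\Theta_L'(g_\varepsilon)\big)=\one_{g_\varepsilon<L}\nabla\log g_\varepsilon,\qquad\varphi_\varepsilon=\rho_\varepsilon*\Theta_L'(g_\varepsilon).
\]
Since $|\nabla\rho|\le\rho$, the function $\log g_\varepsilon$ is $\varepsilon^{-1}$-Lipschitz.
With $\vartheta=\min\{1,(L/g_\varepsilon)^{1/2}\}$, this gives
\begin{equation}\label{eq:theta}
|Y_\varepsilon|\le\varepsilon^{-1}\one_{g_\varepsilon<L},\qquad\one_{g_\varepsilon(v+\varepsilon x)<L}\le\vartheta(v)\,\ee^{|x|/2}.
\end{equation}
On a cube of side $\varepsilon$, the functions $g_\varepsilon$ and $\vartheta$ vary by bounded factors, and the mean of $g$ is at most $Cg_\varepsilon$.

\emph{Step 1. The mollified identity.}
Test \eqref{eq:weak} with $\rho_\varepsilon(y-\cdot)$.
Apply the chain rule in time to $\Theta_L(g_\varepsilon(y))$ and integrate against $\chi_R(y)$.
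The resulting test functions $\rho_\varepsilon*(\chi_R\Theta_L'(g_\varepsilon))$ have first and second derivatives bounded uniformly in $R$, because $|\log g_\varepsilon(y)|\le C_\varepsilon\br y$.
Letting $R\to\infty$ gives
\begin{equation}\label{eq:mollified}
\int\Theta_L(g_{t,\varepsilon})-\int\Theta_L(g_{s,\varepsilon})=-\frac14\int_s^t\cD_g(\xi,\nabla\varphi_\varepsilon).
\end{equation}
At each time, $\int\Theta_L(g_\varepsilon)\to\int\Theta_L(g)$.
Indeed, Jensen's inequality gives one bound, and lower semicontinuity under bounded second moments gives the other.
In Steps~2 and~3 we prove, at times where $D(g)<\infty$, that
\begin{equation}\label{eq:key}
\cD_g(\nabla\varphi_\varepsilon)\le C(1+D(g)),
\end{equation}
with $C$ independent of $\varepsilon$ and locally uniform in time.

\emph{Step 2. A commutator bound.}
We claim that $\cD_g(\nabla\varphi_\varepsilon)\le C(T_1+T_2)$, where
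\[
T_1=\iint G\,\vartheta(v)^2\varepsilon^\gamma\ee^{-r/(8\varepsilon)},\qquad
T_2=\iint G\,\vartheta(v)(\varepsilon+r)^\gamma|(v-w)\times\xi(v)|^2 .
\]
By \eqref{eq:theta}, $|\nabla^2\varphi_\varepsilon|\le C\varepsilon^{-2}\vartheta$.
So the integrand of $\cD_g(\nabla\varphi_\varepsilon)$ is at most $CG\varepsilon^\gamma\vartheta(v)^2$ for $r\le\varepsilon$, and this region contributes at most $CT_1$.

For $r>\varepsilon$, by symmetry it suffices to integrate $Gr^\gamma|(v-w)\times\nabla\varphi_\varepsilon(v)|^2$.
Convolution with a radial kernel commutes with rotations about $w$, and hence with the operator $(v-w)\times\nabla_v$. Therefore
\[
(v-w)\times\nabla\varphi_\varepsilon(v)=\int\rho_\varepsilon(v-y)\,(y-w)\times Y_\varepsilon(y)\md y .
\]
On $\{|v-y|>r/2\}$ we have $|y-w|\le3|v-y|$.
By \eqref{eq:theta}, this part of the integral is at most $C\vartheta(v)\ee^{-r/(8\varepsilon)}$, and it contributes at most $CT_1$.

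On $\{|v-y|\le r/2\}$, the quantity $r$ is comparable to $\varepsilon+|y-w|$.
Apply Jensen's inequality and integrate against $g(v)\md v$. The contribution is at most
\begin{equation}\label{eq:middle}
C\iint g(w)\,g_\varepsilon(y)\,(\varepsilon+|y-w|)^\gamma|(y-w)\times Y_\varepsilon(y)|^2\md y\md w .
\end{equation}
Using the commutation once more, followed by the Cauchy--Schwarz inequality, we get
\[
g_\varepsilon(y)|(y-w)\times Y_\varepsilon(y)|^2\le\one_{g_\varepsilon(y)<L}\int\rho_\varepsilon(y-v)\,g(v)\,|(v-w)\times\xi(v)|^2\md v .
\]
Finally, $(\varepsilon+|y-w|)^\gamma\le(\varepsilon+r)^\gamma(1+|y-v|/\varepsilon)^3$.
Integrating in $y$ with \eqref{eq:theta} bounds \eqref{eq:middle} by $CT_2$. The claim follows.

\emph{Step 3. Bounds for $T_1$ and $T_2$.}
We use the elementary inequality
\begin{equation}\label{eq:cross}
|(v-w)\times\zeta|^2\le C\br w^2\big(|\zeta|^2+|v\times\zeta|^2\big),\qquad\zeta\in\R^3,
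\end{equation}
and its counterpart with $v$ and $w$ exchanged.

Let $\gamma\in[-2,0]$.
By \eqref{eq:Hardy} and the energy bound, $T_1\le C\iint Gr^\gamma\le C(1+D)$.
Moreover, $\int g(w)r^\gamma|(v-w)\times\zeta|^2\md w\le C|\zeta|_v^2$.
On $\{r\ge\br v/2\}$ this follows from \eqref{eq:cross}.
The complement has mass at most $C\br v^{-2}$, and $r^{\gamma+2}\le\br v^{\gamma+2}$ there.
Thus $T_2\le C(1+D)$ by \eqref{eq:Hardy}.

Let $\gamma>0$.
Then $T_1\le1$ and $(\varepsilon+r)^\gamma\le1+r^\gamma$.
The term $1$ is handled by \eqref{eq:cross} and \eqref{eq:Hardy}.
For the term $r^\gamma$, insert $\chi_R(v)\chi_R(w)$ in $\cD_g(\xi)$ and expand the square.
Two integrations by parts bound the mixed term by $C\iint Gr^\gamma$, because $a\in C^2$ and $r\le8R$ on the support.
Letting $R\to\infty$ gives $\iint G\,\xi(v)\cdot a(v-w)\xi(v)\le2D+C$.

Let $\gamma<-2$ and $L<\infty$.
The integral of $g\vartheta^2$ over a cube of side $\varepsilon$ is at most $CL\varepsilon^3$.
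Hence $T_1\le CL\varepsilon^{\gamma+3}\le CL$.
Writing $\xi(v)=(\xi(v)-\xi(w))+\xi(w)$ gives
\[
T_2\le8D+2\int g(w)\Big(\int g(v)\vartheta(v)(\varepsilon+r)^\gamma|(v-w)\times\xi(w)|^2\md v\Big)\md w .
\]
By \eqref{eq:Hardy}, it suffices to bound the inner integral by $C_L|\xi(w)|_w^2$.
For $r\ge\br w/2$, use \eqref{eq:cross}.
The region $1\le r<\br w/2$ has mass at most $C\br w^{-m}\le C\br w^\gamma$, and $r^{\gamma+2}\le1$ there.
For $r\le1$, choose $p_0\in(p_\gamma,2]$ with $m\ge|\gamma|p_0$.
Then $r^{\gamma+2}$ lies locally in the dual space of $L^{p_0}$, and $(g_\varepsilon\vartheta)^{p_0}\le L^{p_0-1}g_\varepsilon$.
Averaging over cubes of side $\varepsilon$ and using H\"older's inequality, we get
\[
\int_{r\le1}g\vartheta\,(\varepsilon+r)^{\gamma+2}\md v\le C\int_{r\le2}g_\varepsilon\vartheta\,r^{\gamma+2}\md v\le C_L\Big(\int_{r\le2}g_\varepsilon\md v\Big)^{1/p_0}\le C_L\br w^{-m/p_0}\le C_L\br w^\gamma .
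\]
This proves \eqref{eq:key} in all cases.

\emph{Step 4. The limit $\varepsilon\to0$.}
Fix a time with $D(g)<\infty$, and put $Y=\one_{g<L}\xi$.
For a bounded, compactly supported function $\zeta$,
\[
\int g\zeta\,\nabla\varphi_\varepsilon=\int\frac{\rho_\varepsilon*(g\zeta)}{g_\varepsilon}\,\one_{g_\varepsilon<L}\nabla g_\varepsilon\longrightarrow\int g\zeta\,Y .
\]
Indeed, the quotient is bounded and tends to $\zeta$ almost everywhere on $\{g>0\}$.
Also $\nabla g_\varepsilon\to\nabla g$ in $L^1_{\rm loc}$, and $\nabla g=0$ almost everywhere on $\{g=0\}\cup\{g=L\}$.
The region at distance greater than one from the support of $\zeta$ contributes $O(\ee^{-c/\varepsilon})$, by \eqref{eq:theta}.

By \eqref{eq:key}, the fields $(v-w)\times(\nabla\varphi_\varepsilon(v)-\nabla\varphi_\varepsilon(w))$ are bounded in $L^2(Gr^\gamma\md v\md w)$.
Test their components against $r^{-\gamma}\zeta_1(v)\zeta_2(w)$, where $\zeta_1,\zeta_2$ are bounded and have disjoint compact supports.
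These functions span a dense subspace.
By the preceding limit, the fields therefore converge weakly to $(v-w)\times(Y(v)-Y(w))$.
It follows that $\cD_g(Y)\le C(1+D(g))$ and $\cD_g(\xi,\nabla\varphi_\varepsilon)\to\cD_g(\xi,Y)$.
By \eqref{eq:key}, the integrand in \eqref{eq:mollified} is dominated by $C(1+D(g))$, so we may pass to the limit there.
\end{proof}

\end{document}
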